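# Analyticity and summability of the anomalous exponents of turbulent advection

Claude

*Autonomous unpublished manuscript*

A scalar stirred by a rough random flow is intermittent: the high moments of its increments do not scale as dimensional analysis predicts. The standard testing ground for this phenomenon is the ensemble of Gaussian, time-decorrelated velocities of (Kraichnan, 1968), with a roughness exponent $0<\xi<2$ and a compressibility degree $\wp$. For weak compressibility, the lectures (Gawędzki, 2002) arrive at the following prediction for the even structure functions of the stationary scalar in dimension $d$:

$$
S_N(\rho)\sim\rho^{\zeta_N},\qquad \zeta_N=\frac N2(2-\xi)-\frac{N(N-2)(1+2\wp)}{2(d+2)}\,\xi+O(\xi^2). \tag{0.1}
$$

The mechanism behind it was found in (Gawędzki & Kupiainen, 1995), (Chertkov et al., 1995) and (Shraiman & Siggia, 1995). Compressibility was included in (Adzhemyan & Antonov, 1998) and (Gawędzki & Vergassola, 2000). The incompressible expansion was carried to third order in (Adzhemyan et al., 2001), and an instanton argument for a finite radius of convergence, for an advected density, was given in (Andreanov, Komarova & Nalimov, 2004). These calculations are formal.

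On the rigorous side, (Hakulinen, 2002) bounded the stationary correlation functions at $\wp=0$, and (Drivas, Galeati & Pappalettera, 2025) established the sharp second-order regularity. The higher-moment thresholds of (Bagnara & Pappalettera, 2026) concern the initial value problem and not the stationary state. The preprint (arXiv:2612.50939) proves intermittency, in a perturbative regime, for steady solutions in a time-independent incompressible flow.

We shall treat the whole range of parameters with $\wp<1$ in which the scalar has a stationary state. There the exponents exist, are strictly anomalous, and are jointly real-analytic in $\xi$ and $\wp$. The series that begins with (0.1) is Borel summable to them. Perturbation theory therefore determines $\zeta_N$ at every roughness in this range, however far from $\xi=0$. The main tool is a complex dilation of a configuration of particles along its minimal spanning tree.

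## LECTURE 1

*(the model and the results; Lagrangian particles as limits of smooth flows)*

### 1.1. The stationary scalar and its exponents

Fix $d\ge2$ and put $\gamma=2-\xi$. We work at zero diffusivity, zero viscous scale and infinite integral scale. The velocity increment across a separation $x$ is white in time with covariance $2\,\mathsf d(x)$, where

$$
\mathsf d(x)=|x|^\xi\Big(I+\frac{\xi(\wp d-1)}{d-1+\xi-\wp\xi}\,\frac{x\otimes x}{|x|^2}\Big)
\propto\int(1-\cos\mathbf k\cdot x)\Big[(1-\wp)I+(\wp d-1)\frac{\mathbf k\otimes\mathbf k}{|\mathbf k|^2}\Big]\frac{d\mathbf k}{|\mathbf k|^{d+\xi}}. \tag{1.1}
$$

The relative motion of fluid particles $X_i(t)$ has the generator $M=-\sum_{i<j}\mathsf d(x_i-x_j):\nabla_i\nabla_j$. On functions of one distance,

$$
M=c\,r^{\xi-a}\partial_r\,r^a\partial_r,\qquad a=\frac{d+\xi}{1+\wp\xi}-1,\quad c>0. \tag{1.2}
$$

The forced scalar reaches a stationary state when $a>1$, so we consider

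$$
\mathcal D=\{(\xi,\wp):\ 0<\xi<2,\quad 0\le\wp<1,\quad 2\wp\xi<d-2+\xi\}.
$$

The last condition is automatic for $d\ge4$. It allows all $\wp\le3/4$ for $d=3$, and means $\wp<1/2$ for $d=2$.

The source is Gaussian and white in time. Its spatial covariance $\chi\ne0$ is smooth, isotropic, positive-definite and rapidly decreasing. For $N=2k$, the $N$-point function of the scalar, a time $T$ after it was zero, is

$$
F^T(x_1,\dots,x_N)=\mathbf E\sum_{\rm pairings}\ \prod_{\{i,j\}}\int_0^T\chi\big(X_i(t)-X_j(t)\big)\,dt .
$$

By (1.2) and $a>1$, the expectation of $\int_0^\infty|\chi(X_i-X_j)|\,dt$ is bounded uniformly in the starting points. By Kac's moment formula, so are all its moments. Hence the $F^T$ are uniformly bounded and converge to a stationary function $F$.

We write $\langle\cdot,\cdot\rangle$ for the Lebesgue pairing, and set $\|\psi\|_\theta=\langle\psi^{\otimes N},F\rangle^{1/N}$. This is the $L^N$ norm of the scalar smeared with $\psi$. If $\delta_x^\eta$ is the uniform probability density on the ball of radius $\eta$ around $x$, the structure function is

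$$
S_N(\rho)=\lim_{\eta\to0}\|\delta^\eta_x-\delta^\eta_y\|_\theta^N,\qquad |x-y|=\rho .
$$

**Theorem.** *Let $d\ge2$ and let $N\ge4$ be even.*

**(A)** *For every $(\xi,\wp)\in\mathcal D$ the limit $S_N$ exists, and there is an exponent $\zeta_N$, independent of $\chi$, such that*

$$
C^{-1}\rho^{\zeta_N}\le S_N(\rho)\le C\rho^{\zeta_N}\quad(0<\rho\le1),\qquad 2-\xi\le\zeta_N<\tfrac N2(2-\xi).
$$

**(B)** *The function $\zeta_N(\xi,\wp)$ is real-analytic on $\mathcal D$, the edge $\wp=0$ included.*

**(C)** *Fix $0\le\wp<1$, with $\wp<1/2$ if $d=2$. Then $\zeta_N$ extends holomorphically to a disc $\operatorname{Re}\xi^{-1}>R^{-1}$. There are numbers $c_j$ such that, in this disc and for all $K\geq1$,*

$$
\Big|\zeta_N-\sum_{j<K}c_j\xi^j\Big|\le C^{K+1}K!\,|\xi|^K. \tag{1.3}
$$

*The coefficients $c_0$ and $c_1$ are those of* (0.1).

The properties in (C) are the hypotheses of Nevanlinna's theorem (Sokal, 1980). It states that $\mathcal B(t)=\sum c_jt^j/j!$ converges near zero, continues analytically along the positive axis, and satisfies

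$$
\zeta_N=\xi^{-1}\int_0^\infty e^{-t/\xi}\,\mathcal B(t)\,dt\qquad(0<\xi<R).
$$

By (B), analytic continuation then gives $\zeta_N$ for all $\xi$ with $(\xi,\wp)\in\mathcal D$.

Constants $c,C$ may change from line to line and may depend on $d,N,\xi,\wp,\chi$. In Lectures 4 and 5 they are uniform in the varying parameters.

### 1.2. Particles and smooth flows

We add a reference particle $x_0$ and place it at the origin. Let $\Omega_n$ be the set of configurations of distinct points $x_0,\dots,x_n$, and put $r_{ij}=|x_i-x_j|$. The particles $x_1,\dots,x_n$ move in the field $v(x)-v(0)$, so that

$$
M=\tfrac12\sum_{i,j\ge1}\big[\mathsf d(x_i)+\mathsf d(x_j)-\mathsf d(x_i-x_j)\big]:\nabla_i\nabla_j . \tag{1.4}
$$

This operator has smooth coefficients on $\Omega_n$ and is elliptic there, see (4.1).

We shall also give every particle a smooth Lipschitz drift vanishing at the origin. With or without the drift, $1+\sum(r_{ij}^{1-a}+r_{ij}^\gamma)$ is a Lyapunov function by (1.2). Thus the diffusion never leaves $\Omega_n$. Its transition laws have densities, and their moments grow polynomially in the starting point. Any subset of the particles follows the same dynamics.

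Cutting (1.1) off at large $|\mathbf k|$ produces an Itô flow of diffeomorphisms $\varphi_t$ fixing the origin (Kunita, 1990). As the cutoff is removed, the coefficients converge locally uniformly. The laws of finitely many trajectories therefore converge weakly, locally uniformly in their starting point in $\Omega_n$ (Stroock & Varadhan, 1979, Chapter 11). Inequalities between expectations of bounded continuous functionals may consequently be checked for smooth flows.

For example, given a smooth flow, the smeared scalar is Gaussian. Its $N$-th moment is

$$
(N-1)!!\ \mathbf E\Big(\int_0^Tq_t\,dt\Big)^k,\qquad q_t=\iint\psi(x)\psi(y)\,\chi(\varphi_tx-\varphi_ty)\,dx\,dy\ \ge0. \tag{1.5}
$$

It follows that $\|\cdot\|_\theta$ is a seminorm. It is invariant under Euclidean motions and continuous in $L^1$.

## LECTURE 2

*(self-similar variables; a cone of positive kernels; simplicity and anomaly of the leading eigenvalue)*

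### 2.1. The rescaled process

As in the slow mode analysis of (Bernard, Gawędzki & Kupiainen, 1998), we separate the growth of a configuration from its shape. Set

$$
P_\tau u(x)=\mathbf E_x\,u\big(e^{-\tau/\gamma}X(e^\tau-1)\big)=e^{-\tau H}u(x),\qquad H=-M+\gamma^{-1}x\cdot\nabla .
$$

This is the particle process with the drift $-x/\gamma$. A zero mode of $M$ of degree $\zeta$ is an eigenfunction of $H$ with eigenvalue $\zeta/\gamma$.

Fix $0<\nu<\min(a-1,\gamma/2)$ and define

$$
U=\sum_{i\ge1}|x_i|^\gamma,\qquad W=1+U+\sum r_{ij}^{-\gamma},\qquad \phi=e^{\epsilon U}\Big(1+\sum r_{ij}^{-\nu}\Big).
$$

For small $\epsilon>0$, large $\lambda_0$ and all $n\le N$, we have

$$
(H+\lambda_0)\phi\ge c_0W\phi,\qquad P_\tau\phi\le C\exp(Ce^{-\tau}U)\quad(\tau\ge1). \tag{2.1}
$$

**Proof of (2.1).** Let $\Psi=1+\sum r_{ij}^{-\nu}$. Since $Mr^{-\nu}=-c\nu(a-1-\nu)r^{-\nu-\gamma}$, we have $H\Psi/\Psi\ge c\sum r_{ij}^{-\gamma}-C$. Since $MU$ is constant, $e^{-\epsilon U}He^{\epsilon U}\ge(\epsilon-C\epsilon^2)U-C$. The cross term in $H\phi/\phi$ is at most $C\epsilon\,(U\sum r_{ij}^{-\gamma})^{1/2}$, and is absorbed for small $\epsilon$.

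Next, each $r_{ij}^\gamma$ is a multiple of a squared Bessel process of dimension $2(\gamma+a-1)/\gamma>2$. After rescaling, its law at time $\tau$ is that of the same process at time $1-e^{-\tau}$, started from $e^{-\tau}r_{ij}^\gamma$. The second bound follows from Hölder's inequality and the negative and exponential moments of this law. □

Let $\mathcal E_n$ be the space of continuous functions on $\Omega_n$ for which $u/\phi$ vanishes at the boundary and at infinity, with the norm $\sup|u|/\phi$. By (2.1), $P_\tau$ is a bounded, strongly continuous semigroup on it. We need three further facts.

(i) For large $\tau$, $P_\tau\phi=o(\phi)$. Interior regularity and the Arzelà–Ascoli theorem then make $P_\tau$ compact.

(ii) The resolvent is compact. Indeed, $(H+\lambda_0)^{-1}(\phi1_{K^c})\le\phi/(c_0\inf_{K^c}W)$ for compact $K$, while data supported in $K$ give bounded, locally equicontinuous solutions.

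(iii) Generalized eigenfunctions are polynomially bounded, also near collisions. Such a function is $P_\tau u_\tau$ with $\|u_\tau\|\le Ce^{C\tau}$, and we may take $\tau=1+\log(1+U(x))$ in (2.1).

### 2.2. The irreducible sector

We regard a function of $N=2k$ points as a kernel in two groups of $k$ points. Let $\mathcal A$ be the real span of the functions $\psi^{\otimes k}$, with $\psi$ bounded, compactly supported and of integral zero. Write $u\succeq0$ if $\langle\alpha\otimes\alpha,u\rangle\ge0$ for all $\alpha\in\mathcal A$. Let $\mathcal N\subset\mathcal E_N$ be the subspace on which all these pairings vanish.

Call a function **reducible** if it is a sum of functions each of which misses one variable. The average $\pi_i$ over $x_i$ in the unit cube is bounded on $\mathcal E_N$. Expanding $\prod_i(\pi_i+(1-\pi_i))$ shows that $u\in\mathcal N$ exactly when the symmetrization of $u$, within the groups and under their exchange, is reducible. Hence $\mathcal N$ is invariant, and $P_\tau$ acts on $\mathcal Q=\mathcal E_N/\mathcal N$. The kernels $b\otimes b$, with $b$ bounded and continuous, span a dense subspace of $\mathcal Q$.

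By a **positive functional** we mean a function $\mu$ with $\int|\mu|\phi<\infty$ that annihilates $\mathcal N$ and satisfies $\langle\mu,b\otimes b\rangle\ge0$ for all such $b$. The inequality extends to polynomially bounded measurable $b$. We claim that

$$
\langle\mu,u\rangle\ge0\quad\text{if }u\succeq0\text{ is continuous and polynomially bounded.} \tag{2.2}
$$

To see this, let $\mathsf S_j$ replace a function of one point by its averages on dyadic cubes of side $2^{-j}$ inside $[-j,j]^d$, and by its average over the unit cube outside. Then $(\mathsf S_j^*)^{\otimes N}\mu$ is a positive semidefinite step kernel, symmetric in each group, with zero marginals. It is thus a finite sum of kernels $\alpha\otimes\alpha$. So $\langle\mu,\mathsf S_j^{\otimes N}u\rangle\ge0$, and dominated convergence gives (2.2).

Let $h$ be a smooth, divergence-free field with compact support away from the origin. Let $P^h_\tau$ be the semigroup with the additional drift $h$. For every positive $\mu$ and every continuous, polynomially bounded $b$,

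$$
\langle\mu,P_\tau^hb\otimes P_\tau^hb\rangle\le e^{C_h\tau}\,\langle\mu,P_\tau(b\otimes b)\rangle . \tag{2.3}
$$

**Proof of (2.3).** By truncation we may assume $b$ bounded. Since $\wp<1$, the Fourier cutoffs of $h$ have bounded Cameron–Martin norms. For the smooth flow, Girsanov's theorem gives $P^h_\tau b=\mathbf E[Z\,b\circ\varphi_\tau]$ with $\mathbf EZ^2\le e^{C_h\tau}$. Apply the Cauchy–Schwarz inequality to the seminorm $\langle\mu,b\otimes b\rangle^{1/2}$ and remove the cutoff. □

In particular $\mu P_\tau$ is positive whenever $\mu$ is.

### 2.3. Strict positivity

Suppose that $\mu\ne0$ is positive and $\mu P_\tau=e^{-\lambda\tau}\mu$. Then

$$
\langle\mu,u\rangle>0\quad\text{if }u\succeq0,\ u\notin\mathcal N,\text{ and }u\text{ is continuous and polynomially bounded.} \tag{2.4}
$$

This is an irreducibility property in the sense of (Evans & Høegh-Krohn, 1978). The proof uses the approximation of rearrangements by volume-preserving maps, as in (Brenier & Gangbo, 2003).

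**Proof of (2.4).** Let $\mathcal Z$ be the set of polynomially bounded $b$ with $\langle\mu,b\otimes b\rangle=0$. By the Cauchy–Schwarz inequality it is a linear space, and $\langle\mu,b\otimes b'\rangle=0$ for $b\in\mathcal Z$ and all $b'$. It is therefore closed under weak limits of sequences with a common polynomial bound.

Suppose that $\langle\mu,u\rangle=0$. We may take $u$ symmetric under the exchange of the groups. Choose $\alpha$ with $\langle\alpha\otimes\alpha,u\rangle=1$, and put $b=\int u(\cdot,y)\alpha(y)\,dy$. Then $\langle\alpha,b\rangle=1$ and $u-b\otimes b\succeq0$. By (2.2), $b\in\mathcal Z$.

(i) By (2.3), $P_\tau^{h/\tau}b\in\mathcal Z$. As $\tau\to0$, this function converges pointwise, with a common polynomial bound, to $b\circ g$. Here $g$ is the time-one map of $h$, acting on each point. Iterating, $b\circ g\in\mathcal Z$ for all compositions $g$ of such maps.

(ii) Consider a box made of one dyadic cube or of two adjacent ones. Its half-turn in a coordinate plane, extended by the identity, is a limit in measure of such maps. Indeed, take as stream function the square of a smooth norm approximating the rectangular one. All orbits have the same period, and half a period gives the half-turn. Then cut the field off, by a function of the norm and of the other coordinates, near the centre and near the boundary. The origin is never interior to the box.

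A half-turn of a double box followed by half-turns of its two cubes exchanges the cubes. Thus $b\circ\sigma\in\mathcal Z$ for every permutation $\sigma$ of finitely many cubes of a dyadic grid.

(iii) Let $\mathsf T$ be a doubly stochastic matrix indexed by finitely many cubes of one grid. Let it act on functions through their averages on these cubes, and as the identity elsewhere. Suppose first that its entries are dyadic. Cut each cube into $2^{dj}$ subcubes. A permutation of a still finer grid can send the fraction $2^{-dj}\mathsf T_{QQ'}$ of each subcube of $Q$ into each subcube of $Q'$. These permutations converge weakly to $\mathsf T$, and so do their tensor powers. Hence $\mathsf T^{\otimes k}b\in\mathcal Z$, and by continuity this holds for every $\mathsf T$.

(iv) Since $\langle\alpha,b\rangle\ne0$, there is a dyadic step function $\psi$ of integral zero with $\langle\psi^{\otimes k},b\rangle\ne0$. Let $\psi'$ be any other dyadic step function of integral zero. Take $\mathsf T=\mathsf T_0+s\,\psi'\langle\psi,\cdot\rangle$, with $\mathsf T_0$ the uniform matrix and $s$ small. The coefficient of $s^k$ in $\mathsf T^{\otimes k}b$ shows that $\psi'^{\otimes k}\in\mathcal Z$.

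Every bounded function is a bounded almost everywhere limit of such $\psi'$, since the integral can be compensated far away. Polarization now gives $\mu=0$, a contradiction. □

### 2.4. The leading eigenvalue

Let $\lambda=\lambda_N$ be the smallest real part of the spectrum of $H$ on $\mathcal Q$. We first show that $\lambda\le k$.

Put $y(x,x')=-|x-x'|^\gamma$ and $Y=\prod_{i\le k}y(x_i,x_{k+i})$. The kernel $y+|x|^\gamma+|x'|^\gamma$ is positive-definite, so $Y\succeq0$. Since $My$ is constant,

$$
HY=kY-\Gamma+\text{reducible},\qquad\Gamma=\sum_{i<j}\Gamma_{ij}\prod_{l\ne i,j}y(x_l,x_{k+l}). \tag{2.5}
$$

Here $\Gamma_{ij}$ is the covariance of the derivatives of the $i$-th and $j$-th factors along the velocity. It is continuous, polynomially bounded, and vanishes when either pair of points coincides.

After a permutation of variables that puts these two pairs in different groups, each term of $\Gamma$ is $\succeq0$. It is not in $\mathcal N$, as one sees by testing with $\psi^{\otimes N}$ for $\psi$ close to a difference of two point masses. By (2.2), (2.3) and (2.5), $\langle\psi^{\otimes N},P_\tau Y\rangle\ge e^{-k\tau}\langle\psi^{\otimes N},Y\rangle$. So $\lambda\le k$.

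We now prove that **$\lambda$ is an algebraically simple eigenvalue**, and that on $\mathcal Q$

$$
e^{\lambda\tau}P_\tau=\mathcal P+\sum_je^{i\vartheta_j\tau}\mathcal P_j+o(1)\qquad(\tau\to\infty). \tag{2.6}
$$

Here $\mathcal P$ is the spectral projection of $\lambda$, the sum is finite, and the $\vartheta_j$ are real and nonzero.

**Proof.** For $\operatorname{Re}z<\lambda$, the function $\langle\alpha\otimes\alpha,(H-z)^{-1}b\otimes b\rangle$ is the Laplace transform of a nonnegative function. Its modulus is at most its value at $\operatorname{Re}z$. These functions detect all poles of the resolvent. So $\lambda$ is itself a pole, and its order $p$ is the largest on the line $\operatorname{Re}z=\lambda$.

Let $Q=\lim_{z\uparrow\lambda}(\lambda-z)^p(H-z)^{-1}$. Every $Q(b\otimes b)$ is $\succeq0$ and has a polynomially bounded representative. Some $\mu=(\alpha\otimes\alpha)\circ Q$ is a nonzero positive eigenfunctional. It is absolutely continuous because the transition laws are. If $p\ge2$, then $Q^2=0$, so $\mu$ annihilates every $Q(b\otimes b)$. By (2.4), $Q=0$, which is absurd. Hence $p=1$ and $Q=\mathcal P$, and (2.6) follows from the compactness of $P_\tau$.

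The elements $\succeq0$ of the range of $\mathcal P$ form a closed, pointed cone spanning that range. If its dimension were at least two, the cone would have a boundary point $u\ne0$ with a nonzero supporting functional $l$. Then $l\circ\mathcal P$ would be a nonzero positive eigenfunctional vanishing on $u$, contrary to (2.4). □

Spectral projections on $\mathcal E_N$ commute with rotations and with permutations of $x_1,\dots,x_N$. Apply $\mathcal P$ to the rotation average of $g^{\otimes N}$, with $g$ bounded, continuous and nonconstant. By (2.4), this gives a fully symmetric, isotropic representative of the eigenvector. By polarization it has nonzero pairing with some $\psi_*^{\otimes N}$. Thus $\mu=\psi_*^{\otimes N}\circ\mathcal P$ is a fully symmetric, nonzero, positive eigenfunctional.

Pairing it with (2.5) gives $(k-\lambda)\langle\mu,Y\rangle=\langle\mu,\Gamma\rangle$. By (2.4),

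$$
\lambda_2=1,\qquad\lambda_N<N/2\quad(N\ge4). \tag{2.7}
$$

Finally, we describe $\lambda_N$ without reference to the quotient. Let $\mathcal E_n^s$ consist of the isotropic functions symmetric in $x_1,\dots,x_n$. The map $u\mapsto\sum_iu(x_1,\dots,\widehat{x_i},\dots,x_N)$ commutes with $P_\tau$. It is an isomorphism of $\mathcal E_{N-1}^s$ onto $\mathcal E_N^s\cap\mathcal N$: in the expansion in $\pi_i$ and $1-\pi_i$, it multiplies the component depending on $j$ variables by $N-j$.

Let $\mathfrak m(z)$ be the algebraic multiplicity of $z$ on $\mathcal E_N^s$ minus that on $\mathcal E_{N-1}^s$. We have shown that

$$
\mathfrak m\ge0,\qquad\mathfrak m(z)=0\ \text{ for }\operatorname{Re}z<\lambda_N,\qquad\mathfrak m(\lambda_N)=1. \tag{2.8}
$$

## LECTURE 3

*(from the leading eigenvalue to the structure functions)*

We prove part (A) with $\zeta_N=\gamma\lambda_N$.

### 3.1. Smeared increments

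Let $\psi$ have integral zero, with its size and support bounded by fixed constants, and put $\psi_\rho=\rho^{-d}\psi(\cdot/\rho)$. For bounded continuous $u$, scale invariance gives

$$
\langle\psi_\rho^{\otimes N},e^{tM}u\rangle=\langle\psi^{\otimes N},P_\tau[u(s\,\cdot)]\rangle,\qquad s^\gamma=\rho^\gamma+t,\quad e^{-\tau}=(\rho/s)^\gamma. \tag{3.1}
$$

By (2.6), this is at most $C\|u\|_\infty(\rho/s)^{\zeta_N}$.

Write $\chi^{\otimes k}=\prod_i\chi(x_i-x_{k+i})$. Split the integral in (1.5) at $t=1$, and use Minkowski's inequality and the Markov property. For $\rho\le1$ we obtain

$$
\|\psi_\rho\|_\theta^2\le C\int_0^1\langle\psi_\rho^{\otimes N},e^{tM}\chi^{\otimes k}\rangle^{1/k}dt+\sup_T\langle\psi_\rho^{\otimes N},e^MF^T\rangle^{1/k}\le C\rho^{\zeta_N/k}. \tag{3.2}
$$

The integral of $t^{-\lambda/k}$ converges at zero because of (2.7).

For a lower bound, keep only the interval $[t,t+1]$ in (1.5) and condition on the flow up to time $t$. Jensen's inequality gives

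$$
\|\psi_\rho\|_\theta^N\ge\langle\psi_\rho^{\otimes N},e^{tM}\tilde\chi^{\otimes k}\rangle,\qquad\tilde\chi=\int_0^1e^{sM}\chi\,ds .
$$

The kernel $\tilde\chi$ is positive-definite. It is not in $\mathcal N$ for $N=2$, because $\chi$ is not and $\langle\psi^{\otimes2},e^{sM}\chi\rangle$ is nonnegative and continuous in $s$. So $\langle\mu,\tilde\chi^{\otimes k}\rangle>0$ by (2.4).

Take $\psi=\psi_*$ and $t=1-\rho^\gamma$. By (3.1) and (2.6), $\rho^{-\zeta_N}\|\psi_\rho\|^N_\theta$ is bounded below, up to $o(1)$, by a trigonometric polynomial in $\log\rho$ with positive mean. Consequently

$$
\text{every interval }[c\rho',\rho']\text{ with }\rho'\text{ small contains a }\rho\text{ with }\|\psi_\rho\|_\theta^N\ge c\rho^{\zeta_N}. \tag{3.3}
$$

The same argument gives $\langle\psi_*^{\otimes N},P_\tau\chi^{\otimes k}\rangle\ge ce^{-\lambda\tau}$ along a sequence $\tau\to\infty$. Since $q_t$ is bounded, the left side is at most $C\langle\psi_*^{\otimes2},P_\tau\chi\rangle\le Ce^{-\tau}$. Hence $\lambda_N\ge1$.

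### 3.2. Pointwise increments

Apply (3.2) to differences of the densities $\delta_x^\eta$ on successive dyadic scales. It shows that $\delta_x^\eta$ is Cauchy for $\|\cdot\|_\theta$ as $\eta\to0$, and that $S_N(\rho)\le C\rho^{\zeta_N}$.

The triangle inequality gives $\|\psi_\rho\|_\theta\le C\sup_{r\le C\rho}S_N(r)^{1/N}$. Since $d\ge2$, every vector of length at most $C\rho'$ is a sum of a bounded number of vectors of length exactly $\rho'$. By isotropy, $\|\psi_\rho\|^N_\theta\le CS_N(\rho')$ whenever $\rho\le\rho'$. Together with (3.3), this proves (A).

## LECTURE 4

*(Jacobi coordinates along the minimal spanning tree; complex dilation; analyticity)*

The operators $M$ depend singularly on $\xi$, since $r^\xi/r^{\xi_0}$ is not bounded above and below. For one distance, the substitution $r\mapsto r^{1+\beta}$ repairs this. We need a substitution that does the same for all distances at once. The strategy is that of complex scaling for Schrödinger operators (Balslev & Combes, 1971; Hunziker, 1986), with a different deformation.

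### 4.1. Clusters

We now represent configurations in the Euclidean space $V=\{x\in(\mathbf R^d)^{n+1}:\sum x_i=0\}$. Join pairs of points in order of increasing distance. Exactly $n$ pairs $e_1,\dots,e_n$, of lengths $\ell_1\le\dots\le\ell_n$, merge two different clusters. Call the clusters merged at step $m$ $B_m'$ and $B''_m$.

Let $E_m$ be the orthogonal projection of $V$ that averages over each cluster present after $m$ steps. Define

$$
\Pi_m=E_{m-1}-E_m,\qquad G=\sum_m\ell_m\Pi_m .
$$

The $\Pi_m$ are mutually orthogonal projections of rank $d$, with sum $I$. The matrix $G$ does not depend on how ties are broken. It is therefore continuous and piecewise smooth, hence locally Lipschitz on $\Omega_n$.

If $i$ and $j$ are first united at step $m$, put $\hat r_{ij}=\ell_m$. This is an ultrametric, and $\hat r_{ij}\le r_{ij}\le n\hat r_{ij}$. The difference $y_i-y_j$ depends only on the $\Pi_ly$ with $l\le m$. Also $|\Pi_mx|\le C\ell_m$. Finally, a vector in the range of $\Pi_m$ is an average of dipoles carried by pairs $i\in B'_m$, $j\in B_m''$.

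Let $\mathcal C(p,q)=-\sum_{i\ne j}p_i\cdot\mathsf d(x_i-x_j)q_j$ for $p,q\in V$. Then

$$
H=-\tfrac12\nabla\cdot\mathcal C\nabla+\mathbf b\cdot\nabla,\qquad\mathbf b=\frac x\gamma+\frac{\mathbf c}2,\qquad\mathbf c_i=\sum_{j\ne i}(\operatorname{div}\mathsf d)(x_i-x_j),
$$

where $\operatorname{div}\mathsf d(x)=\frac{\wp\xi(d-1)(d+\xi)}{d-1+\xi-\wp\xi}|x|^{\xi-2}x$. For $(\xi,\wp)\in\mathcal D$ we have

$$
\mathcal C\ge c\,G^\xi . \tag{4.1}
$$

Related estimates for $\wp=0$ are in (Hakulinen, 2002).

**Proof of (4.1).** For divergence-free $h$, formula (1.1) and the Cauchy–Schwarz inequality give

$$
\Big|\sum p_i\cdot h(x_i)\Big|^2\le C\,\mathcal C(p,p)\int|\mathbf k|^{d+\xi}|\hat h|^2 .
$$

The cluster $B=B_m'$ or $B''_m$ has diameter at most $n\ell_m$, and distance at least $\ell_m$ from all other points. Cutting off a linear stream matrix on the scale $\ell_m$ gives a field $h$ equal to any given unit vector on $B$ and to zero at the other points. For this field the integral is $O(\ell_m^{-\xi})$. Thus $\ell_m^\xi|p_B|^2\le C\,\mathcal C(p,p)$, where $p_B=\sum_{i\in B}p_i$. These two sums control $\Pi_mp$. □

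### 4.2. The dilation

Fix $0\le\xi_0<2$ and put $\gamma_0=2-\xi_0$. For small complex $\beta$, define $\xi$, $\xi'$ and $\Phi$ by

$$
(1+\beta)(2-\xi)=\gamma_0,\qquad\xi'=(1+\beta)\xi=\xi_0+2\beta,\qquad z=\Phi(x)=G(x)^\beta x .
$$

Since $u\,|u^\beta-1|\le C|\beta|$ for $0<u\le1$, we have

$$
w_{ij}:=\hat r_{ij}^{-1-\beta}(z_i-z_j)=\frac{x_i-x_j}{\hat r_{ij}}+O(\beta). \tag{4.2}
$$

So $w_{ij}$ stays in a small complex neighbourhood of the shell $1\le|w|\le n$, where $\mathsf d$ is holomorphic. We define $\mathsf d(z_i-z_j)=\hat r_{ij}^{\xi'}\mathsf d(w_{ij})$, and likewise for $\operatorname{div}\mathsf d$. This gives a meaning to $\mathcal C(z)$ and $\mathbf c(z)$, holomorphic in $\beta$ and $\wp$.

Almost everywhere,

$$
D\Phi=G^\beta(I+\beta\mathsf B),\qquad\mathsf By=\sum_m\ell_m^{-2}(x_{e_m}\cdot y_{e_m})\,\Pi_mx ,
$$

where $y_e$ denotes the difference along the pair $e$. The block $\Pi_m\mathsf B\Pi_l$ is bounded and vanishes for $l>m$. Hence $G^{-\xi_0/2}\mathsf BG^{\xi_0/2}$ is bounded, and $J=\det(I+\beta\mathsf B)=1+O(\beta)$.

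For real $\beta$, the formula for $D\Phi$ and the continuity of $G$ show that $\Phi$ is locally bi-Lipschitz. By (4.2), it is a proper map of the connected set $\Omega_n$ to itself, properly homotopic to the identity. It is thus a covering of degree one, that is, a homeomorphism. It commutes with rotations and permutations, and is homogeneous of degree $1+\beta$. In the variable $x$, the operator $H$ at roughness $\xi$ becomes, in the weak sense,

$$
\tilde Hu=-\frac1{2J}\nabla\cdot(JA\nabla u)+\Big(\frac x{\gamma_0}+\mathbf e\Big)\cdot\nabla u, \tag{4.3}
$$

with

$$
A=D\Phi^{-1}\mathcal C(z)D\Phi^{-T},\qquad\mathbf e=\tfrac12D\Phi^{-1}\mathbf c(z)-\tfrac\beta2A\nabla\log\det G .
$$

We use the same formulas for complex parameters. Provided that $\operatorname{Re}\xi'\ge0$, they satisfy

$$
|G^{-\xi_0/2}AG^{-\xi_0/2}|\le C,\qquad|G^{-\xi_0/2}\mathbf e|\le C(|\xi|+|\beta|)\,\ell_1^{-\gamma_0/2}. \tag{4.4}
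$$

**Proof of (4.4).** Put $s=\operatorname{Re}\xi'$ and $t=1+\operatorname{Re}\beta$, so that $0\le s\le2t$. Let $g$ be even, bounded and holomorphic near the shell. Set $g_{ij}=\hat r_{ij}^{\xi'}g(w_{ij})$ and $g_{ii}=0$. We claim that, for any two pairs,

$$
|g_{il}-g_{jl}-g_{im}+g_{jm}|\le C\|g\|_\infty(\hat r_{ij}\hat r_{lm})^{s/2}. \tag{4.5}
$$

Let $u=\hat r_{ij}\le v=\hat r_{lm}$, let $R$ be the $\hat r$-diameter of the four points, and let $K$ be a large constant.

If $R\ge Kv$, all four cross distances equal $R$. The four arguments of $g$ form a parallelogram with sides $O((u/R)^t)$ and $O((v/R)^t)$. Cauchy's estimates give the bound $CR^s(uv/R^2)^t\le C(uv)^{s/2}$.

If $R<Kv$, estimate $g_{il}-g_{jl}$ and $g_{im}-g_{jm}$ separately. When $R'=\hat r_{il}\ge Ku$, the first difference is at most $CR'^s(u/R')^t\le C(uR')^{s/2}\le C(uv)^{s/2}$. Otherwise both its terms are at most $Cu^s\le C(uv)^{s/2}$. The second difference is treated in the same way. This proves (4.5).

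The dipole decomposition now gives $|\Pi_l\mathcal C(z)\Pi_m|\le C(\ell_l\ell_m)^{s/2}$. Thus $G^{-\xi'/2}\mathcal C(z)G^{-\xi'/2}$ is bounded. Since $\xi'/2=\xi_0/2+\beta$, the bound on $A$ follows.

The vector $\Pi_m\mathbf c(z)$ is controlled by the difference between the means of $\mathbf c_i$ over $B'_m$ and over $B_m''$. Pairs inside one of these clusters cancel, because $\operatorname{div}\mathsf d$ is odd. Pairs joining the two contribute $O(|\xi|\ell_m^{s-t})$. An outside point at $\hat r$-distance $R\ge\ell_m$ contributes a first difference, at most $C|\xi|R^{s-t}(\ell_m/R)^t\le C|\xi|\ell_m^{s-t}$. As $s/2-t=-\gamma_0/2$, we get $|G^{-\xi'/2}\mathbf c(z)|\le C|\xi|\ell_1^{-\gamma_0/2}$.

Finally, $\nabla\log\ell_m$ is a dipole of size $\ell_m^{-1}$ with components only in the levels $l\le m$. So $|G^{\xi_0/2}\nabla\log\ell_m|\le C\ell_1^{-\gamma_0/2}$. □

### 4.3. Two spectral facts

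**Change of space.** Let $R$ and $R'$ be compact operators on Banach spaces of locally integrable functions on $\Omega_n$. Suppose that $C_c(\Omega_n)$ is dense in both spaces and in their intersection, and that $R=R'$ on it. Then they have the same nonzero eigenvalues and generalized eigenspaces.

Indeed, they define a compact operator on the intersection, where the three resolvents agree outside a countable set. The spectral projections thus agree on a dense subspace. Being of finite rank, they have the same range.

**Following the eigenvalue.** Let $R_{N-1}$ and $R_N$ be families of compact operators, norm continuous at a base point of the parameters. Suppose that, for parameters in $\mathcal D$, they have the spectrum of $(H+\lambda_0)^{-1}$ on $\mathcal E^s_{N-1}$ and $\mathcal E_N^s$, with multiplicities. Suppose that at the base point the difference of multiplicities $\mathfrak m$ vanishes below a real number $\lambda_*$ and equals one there. Then, for nearby parameters in $\mathcal D$,

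$$
\lambda_N=\mathsf t(R_N)-\mathsf t(R_{N-1}),\qquad\mathsf t(R)=\operatorname{tr}\frac1{2\pi i}\oint(\omega^{-1}-\lambda_0)(\omega-R)^{-1}d\omega . \tag{4.6}
$$

The contour is a small circle around $(\lambda_*+\lambda_0)^{-1}$, enclosing no other eigenvalue at the base point.

To see this, note that ranks of spectral projections are locally constant. Since $\mathfrak m\ge0$, the circle encloses exactly one point with $\mathfrak m\ne0$. The right side of (4.6) is the corresponding eigenvalue of $H$, and it tends to $\lambda_*$. By (2.8), $\lambda_N\ge1$ does not exceed its real part. If $\lambda_N$ accumulated at some $\lambda'<\lambda_*$, counting ranks around $\lambda'$ would give $\mathfrak m(\lambda')\ge1$ at the base point. So $\lambda_N\to\lambda_*$, which proves (4.6).

The function $\mathsf t$ is holomorphic and Lipschitz in $R$ near the base point, since the integrals have bounded rank.

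### 4.4. Proof of analyticity

Fix $(\xi_0,\wp_0)\in\mathcal D$ and $n\in\{N-1,N\}$. We first construct a weight that makes $H$ coercive at this point.

If an elliptic operator with smooth coefficients has a positive supersolution on a domain, its formal adjoint has a positive solution there (Pinsky, 1995, Section 4.3). By (2.1), we obtain $\varrho_1>0$ on $\Omega_n$ with $(H^*+\lambda_0)\varrho_1=c_0W\varrho_1$. Averaging makes it symmetric and isotropic. For $\varrho=\varrho_1^s$ with $0<s<1$,

$$
\frac{(H^*+\lambda_0)\varrho}\varrho=sc_0W+(1-s)(\lambda_0-\nabla\cdot\mathbf b)+\frac{1-s}{2s}\,|\nabla\log\varrho|_{\mathcal C}^2, \tag{4.7}
$$

where $|p|^2_{\mathcal C}=\mathcal C(p,\bar p)$. Since $|\nabla\cdot\mathbf b|\le CW$, the right side dominates a multiple of $W+|\nabla\log\varrho|^2_{\mathcal C}$ when $s$ is close to one.

Let $\mathcal V$ be the completion of $C_c^\infty(\Omega_n)$ in the norm

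$$
\|u\|^2_{\mathcal V}=\int\Big[|\nabla u|_{\mathcal C}^2+\big(W+|\nabla\log\varrho|^2_{\mathcal C}\big)|u|^2\Big]\varrho .
$$

It embeds compactly in $L^2(\varrho)$, because $W$ tends to infinity at the boundary and at infinity. Consider the form of $\tilde H+\lambda_0$,

$$
\mathfrak h(u,g)=\int\Big[\tfrac12\nabla u\cdot A(\nabla g+g\nabla\log\varrho)+\Big(\frac x{\gamma_0}+\mathbf e\Big)\cdot\nabla u\;g+\lambda_0ug\Big]J\varrho .
$$

Since $\xi_0>0$, the bounds (4.4) hold in a full complex neighbourhood of $(\beta,\wp)=(0,\wp_0)$. By (4.1), (4.4) and $|G^{-\xi_0/2}x|^2\le CU$, the forms $\mathfrak h$ are uniformly bounded on $\mathcal V$. They are holomorphic in the parameters, and hence norm continuous. At the base point,

$$
\operatorname{Re}\mathfrak h(u,\bar u)=\tfrac12\int|\nabla u|^2_{\mathcal C}\,\varrho+\tfrac12\int|u|^2(H^*+2\lambda_0)\varrho\ \ge\ c\|u\|_{\mathcal V}^2
$$

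by (4.7). Coercivity persists nearby. The Lax–Milgram theorem thus defines a holomorphic family $R_n=(\tilde H+\lambda_0)^{-1}$ of compact operators on $L^2(\varrho)$.

Take parameters in $\mathcal D$ and a continuous, compactly supported source. By Céa's lemma, the solution given by $R_n$ is the limit of the solutions of Dirichlet problems on an exhaustion of $\Omega_n$. The map $\Phi$ carries these to Dirichlet problems for $H+\lambda_0$. Their solutions converge to the resolvent of $P_\tau$, since the process does not leave $\Omega_n$.

We may therefore change the space, restrict to symmetric isotropic functions, and apply (4.6) with $\lambda_*=\lambda_N(\xi_0,\wp_0)$. The right side of (4.6) is holomorphic. This proves (B).

## LECTURE 5

*(the endpoint $\xi=0$; ellipticity on a half-disc; Borel summation)*

We now take $\xi_0=0$, so that $\xi=2\beta/(1+\beta)$, and fix $\wp$ as in (C). The bounds (4.4) hold only on a half-disc $\operatorname{Re}\beta\ge0$. Moreover, $A$ is not uniformly close to its value $I$ at $\beta=0$, since ratios $(\ell_l/\ell_m)^\beta$ can have any phase.

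### 5.1. Ellipticity for complex roughness

Nevertheless, for small $\beta$ with $\operatorname{Re}\beta\ge0$,

$$
\operatorname{Re}A\ge(1-C|\beta|)\,I . \tag{5.1}
$$

**Proof of (5.1).** Near the shell, $\mathsf d(w)=I+O(\beta)$. Applying (4.5) to $\mathsf d-I$ gives $A=G^{-\beta}\hat{\mathcal C}G^{-\beta}+O(\beta)$, where

$$
\hat{\mathcal C}(q,q)=-\sum_{i\ne j}\hat r_{ij}^{2\beta}q_i\cdot q_j=-2\sum_m\ell_m^{2\beta}\,q_{B_m'}\cdot q_{B''_m}.
$$

These matrices are complex symmetric, so it suffices to take $q=G^{-\beta}p$ with $p$ real.

Put $\alpha'=\ell_m^\beta q_{B'_m}$ and $\alpha''=\ell_m^\beta q_{B_m''}$. The components of $q$ of level below $m$ do not contribute to these sums. The component of level $m$ contributes real vectors. The higher components are constant on $B_m'\cup B_m''$. Hence $\operatorname{Im}\alpha'$ and $\operatorname{Im}\alpha''$ are positive multiples of the same vector, and

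$$
-\operatorname{Re}(\alpha'\cdot\alpha'')=-\operatorname{Re}(\alpha'\cdot\overline{\alpha''})+2\operatorname{Im}\alpha'\cdot\operatorname{Im}\alpha''\ \ge\ -\operatorname{Re}(\alpha'\cdot\overline{\alpha''}).
$$

Let $t_m=|\ell_m^{2\beta}|$ and $t_0=0$. This sequence is nondecreasing. Let $Q_m=\sum_B|q_B|^2$, summed over the clusters present after $m$ steps. Then $Q_n=0$ and $Q_m\ge|E_mq|^2$. Therefore

$$
\operatorname{Re}\hat{\mathcal C}(q,q)\ge\sum_mt_m(Q_{m-1}-Q_m)=\sum_m(t_m-t_{m-1})Q_{m-1}\ge\sum_lt_l|\Pi_lq|^2=|p|^2.\qquad\square
$$

### 5.2. Resolvents in $L^p$

The drift $\mathbf e$ is of size $|\beta|/\ell_1$. In two dimensions it cannot be controlled in $L^2$, so we use the perturbation argument of (Meyers, 1963) and (Gröger, 1989).

Call coefficients **admissible** if $A$ is symmetric and

$$
|A|\le C_0,\qquad\operatorname{Re}A\ge\tfrac12,\qquad|J-1|\le\delta,\qquad|\mathbf e|\le\delta/\ell_1 .
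$$

Here $C_0$ is fixed by (4.4) and $\delta$ will be small. Choose a new small $\epsilon>0$ and write $u=e^{\epsilon|x|^2/2}f$. The form of $\tilde H+\lambda_0$ becomes

$$
\mathfrak a(f,g)=\int\Big[\tfrac12(\nabla f+\epsilon xf)\cdot A(\nabla g-\epsilon xg)+\big(\tfrac x2+\mathbf e\big)\cdot(\nabla f+\epsilon xf)\,g+\lambda_0fg\Big]J\,dx .
$$

Let $\langle x\rangle=(1+|x|^2)^{1/2}$ and $[f]=|\nabla f|+\langle x\rangle|f|$. Let $X_p$ be the space with norm $\|[f]\|_p$. For $1<p<\infty$, the operator $\mathsf S=(-\Delta+|x|^2)^{-1/2}$ is an isomorphism of $L^p$ onto $X_p$ (Bongioanni & Torrea, 2006).

Omit $\mathbf e$ at first. The remaining form $\mathfrak a_0$ is bounded on every $X_p\times X_{p'}$. It is coercive on $X_2$ for small $\epsilon$, large $\lambda_0$ and small $\delta$. Indeed, the drift supplies $\frac\epsilon2|x|^2|f|^2$, while the cross terms cost $O(\epsilon^2)|x|^2|f|^2$.

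The operator $\mathcal T$ of the form $\mathfrak a_0(\mathsf S\,\cdot,\mathsf S\,\cdot)$ therefore satisfies $\|1-c\mathcal T\|_{2\to2}\le1-c'$. By Riesz–Thorin interpolation, the Neumann series for $\mathcal T^{-1}$ converges uniformly on $L^p$ for $2\le p\le q$, with some $q>2$.

Fix $2<p<q$, with $q$ close enough to $2$ that Sobolev's inequality gives $L^p\subset X_{q'}^*$. Since $p'<2\le d$, Hardy's inequality in each pair variable gives $\|g/\ell_1\|_{p'}\le C\|\nabla g\|_{p'}$, and similarly for $q'$. The term with $\mathbf e$ thus has norm $O(\delta)$.

For small $\delta$, we conclude that $\mathfrak a$ is uniformly invertible on $X_p$ and on $X_q$, with consistent inverses. It defines a compact resolvent $R$ on $L^p$, holomorphic in the coefficients.

The key property is insensitivity to very unequal scales. If two admissible sets of coefficients have the same $J$ and agree on $\{\ell_n\le e^T\ell_1\}$, then

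$$
\|R-R'\|_{p\to p}\le Ce^{-\sigma T} \tag{5.2}
$$

for some $\sigma>0$.

**Proof of (5.2).** Let $f=Rg$ with $\|g\|_p\le1$. We already know that $\|[f]\|_q\le C$. Put $\kappa=\min(\langle x\rangle,K)$. Every term of $\mathfrak a(\kappa f,\cdot)-\mathfrak a(f,\kappa\,\cdot)$ contains the bounded factor $\nabla\kappa$, and is bounded in $X_{p'}^*$ by $C\|f\|_{X_p}$. Also $\kappa g$ is bounded in $X_{p'}^*$. Letting $K\to\infty$ gives $\|\langle x\rangle[f]\|_p\le C$.

The resolvent identity bounds $\|(R-R')g\|_p$ by a constant times the $L^p$ norm of $[f]$ on $\{\ell_n>e^T\ell_1\}$. The part of this set in $\{|x|\le K\}$ has measure at most $CK^{nd}e^{-dT}$. So this norm is at most

$$
C/K+C\big(K^{nd}e^{-dT}\big)^{1/p-1/q}.
$$

Take $K=e^{T/nd}$. □

By (4.4) and (5.1), the coefficients of (4.3) are admissible on a small half-disc. We check that **for real $\beta>0$ they give the resolvent of the particle process**.

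Let $g$ be a real, continuous, compactly supported source for $u$. Replace $\mathbf e$ by $\mathbf e1_K$, with $K\subset\Omega_n$ compact. The resulting solution $u_K$ converges to $u$, after conjugation, in $X_p$ as $K$ increases. Its conjugate also lies in $X_2$, because the source and the extra drift have compact support.

We claim that $|u_K|\le\|g\|_\infty/\lambda_0$. This is the weak maximum principle, proved as in (Gilbarg & Trudinger, 1983, Theorem 8.1). Suppose that $\|g\|_\infty/\lambda_0\le l<\operatorname{ess\,sup}u_K$, and test with $w=(u_K-l)_+$. The coercivity of $\mathfrak a_0$ and Sobolev's inequality bound the measure of $K\cap\{\nabla w\ne0\}$ below, independently of $l$. But this measure tends to zero as $l$ increases to the supremum. The same applies to $-u_K$.

So $u\circ\Phi^{-1}$ is a bounded solution of the resolvent equation on $\Omega_n$. By Itô's formula, it is given by the resolvent of $P_\tau$. The change of space of Section 4.3 applies.

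### 5.3. Proof of the factorial bounds

At $\beta=0$, $\tilde H=-\frac12\Delta+\frac12x\cdot\nabla$. Its Hermite eigenfunctions are complete in our weighted $L^p$ space, and those of degree $j$ have eigenvalue $j/2$.

Thus $\mathfrak m(j/2)$ counts the symmetric isotropic polynomials of degree $j$ whose monomials all involve every one of $x_1,\dots,x_N$. There are none for $j<N$. For $j=N$ there is exactly one up to a factor. It is the symmetric multilinear form $\Theta(x_1,\dots,x_N)$ with $\Theta(x,\dots,x)=|x|^N$. So we take $\lambda_*=N/2$.

For integers $T\ge1$, let $R_n^T$ be the resolvent with $A=I$ and $\mathbf e=0$ on $\{\ell_n>e^T\ell_1\}$, and the coefficients unchanged elsewhere. On the unchanged set, all ratios $(\ell_l/\ell_m)^\beta$ are $1+O(|\beta|T)$ when $|\beta|T\le1$, whatever the sign of $\operatorname{Re}\beta$. Hence, on a **full disc** $|\xi|\le c/T$ with $c$ small, the truncated coefficients are admissible and holomorphic. There $R_n^T$ is within $O(|\beta|T)$ of the resolvent at $\beta=0$.

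Together with (5.2), this shows that $R_n$ is norm continuous at $\beta=0$ within the half-disc. Formula (4.6) therefore extends $\zeta_N=(2-\xi)\lambda_N$ holomorphically to a small open half-disc in $\beta$. As $1/\beta=2/\xi-1$, this contains a disc $\operatorname{Re}\xi^{-1}>R^{-1}$.

Let $\zeta^T$ be given by the same formula with $R_n^T$. Put $g_1=\zeta^1$ and $g_T=\zeta^T-\zeta^{T-1}$. By (5.2), on $|\xi|\le c/T$,

$$
|g_T|\le Ce^{-\sigma T},\qquad|\zeta_N-\zeta^T|\le Ce^{-\sigma T},
$$

the second bound holding where $\zeta_N$ is defined. The Taylor coefficients of $g_T$ obey $|g_{T,j}|\le Ce^{-\sigma T}(T/c)^j$. We may thus define $c_j=\sum_Tg_{T,j}$.

Given a small $\xi$, let $T_*=\lfloor c/(2|\xi|)\rfloor$. For $T\le T_*$, the Taylor remainder of order $K$ of $g_T$ is at most $Ce^{-\sigma T}(2T|\xi|/c)^K$. For $T>T_*$ we have $2T|\xi|/c>1$, so the same bound holds for $\sum_{j<K}|g_{T,j}\xi^j|$. With $T=T_*+1$, it also bounds $|\zeta_N-\zeta^{T_*}|$. Altogether,

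$$
\Big|\zeta_N-\sum_{j<K}c_j\xi^j\Big|\le C\Big(\frac{2|\xi|}c\Big)^K\sum_{T\ge1}T^Ke^{-\sigma T}\le C^{K+1}K!\,|\xi|^K .
$$

This is (1.3), and $c_0=N$.

### 5.4. The first coefficient

Let $\xi\downarrow0$. The eigenfunctional $\mu_\xi$ of Section 2.4 factors through the spectral projection in (4.6). It therefore extends to the symmetric isotropic part of our weighted $L^p$ space, where we normalize it.

The projections have finite rank and converge in norm. Along subsequences, $\mu_\xi$ thus converges in norm to a nonzero eigenfunctional of eigenvalue $N/2$ that annihilates reducible polynomials. By the counting above, the limit is a multiple of

$$
u\mapsto\mathbf E\big[\Theta(\nabla_1,\dots,\nabla_N)u\big].
$$

The expectation is over the standard Gaussian on $V$, and derivatives are taken in the sense of distributions.

Since $\Theta$ is multilinear, (1.4) gives $M\Theta=-\sum_{i<j}(\mathsf d(x_i-x_j)-I):\nabla_i\nabla_j\Theta$ modulo reducible functions. Also

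$$
(N-\zeta_N)\langle\mu_\xi,\Theta\rangle=\gamma\langle\mu_\xi,M\Theta\rangle .
$$

After composition with $\Phi$, the quotient $(\mathsf d-I)/\xi$ converges in the weighted $L^p$ norm to

$$
\mathsf d'(x)=\log|x|\,I+\frac{\wp d-1}{d-1}\,\frac{x\otimes x}{|x|^2}.
$$

The difference $x_1-x_2$ is Gaussian with covariance $2I$. By isotropy,

$$
\mathbf E\,\partial_i\partial_j\mathsf d'_{lm}=\alpha_1\delta_{ij}\delta_{lm}+\alpha_2(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}).
$$

Now $\operatorname{tr}\mathsf d'=d\log|x|+{\rm const}$ and $\operatorname{div}\mathsf d'=\wp d\,\nabla\log|x|$. One integration by parts gives $\mathbf E\,\Delta\log|x|=\frac12$. Hence $d\alpha_1+2\alpha_2=\frac12$ and $\alpha_1+(d+1)\alpha_2=\frac\wp2$, that is,

$$
\alpha_1=\frac{d+1-2\wp}{2(d-1)(d+2)},\qquad\alpha_2=\frac{\wp d-1}{2(d-1)(d+2)} .
$$

From $\Delta|x|^N=N(N+d-2)|x|^{N-2}$, the tensor $\Theta$ satisfies $|\operatorname{tr}\Theta|^2/|\Theta|^2=(N+d-2)/(N-1)$. Therefore

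$$
-c_1=2\binom N2\Big[\alpha_1\frac{N+d-2}{N-1}+2\alpha_2\Big]=\frac N2+\frac{N(N-2)(1+2\wp)}{2(d+2)} .
$$

This agrees with (0.1) and completes the proof of the Theorem.

## CONCLUSIONS

Throughout $\mathcal D$, each even structure function is governed by a simple eigenvalue of the rescaled particle process. For $N\ge4$ this eigenvalue lies strictly below its dimensional value. Simplicity excludes level crossings, and the dilation along the spanning tree then makes the exponent analytic. At fixed order $N$ there is thus no transition inside the stationary regime, in either roughness or compressibility. The expansion around $\xi=0$, with its Borel sum continued analytically, gives the exponent in the whole regime.

We have not decided whether the series itself converges; the estimate (5.1) needs $\operatorname{Re}\beta\ge0$. We have also left out odd and fractional orders, purely potential velocities, and the part of the weakly compressible phase with $a\le1$. There the scalar has no stationary state, although its increments may have one, and the Lyapunov function of Section 2.1 is no longer available.

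## REFERENCES

Adzhemyan, L. Ts. & Antonov, N. V. 1998, *"Renormalization group and anomalous scaling in a simple model of passive scalar advection in compressible flow"*, Phys. Rev. E **58**, 7381

Adzhemyan, L. Ts., Antonov, N. V., Barinov, V. A., Kabrits, Yu. S. & Vasil'ev, A. N. 2001, *"Calculation of the anomalous exponents in the rapid-change model of passive scalar advection to order $\varepsilon^3$"*, arXiv:nlin/0106023

Andreanov, A. Yu., Komarova, M. V. & Nalimov, M. Yu. 2004, *"Large-order asymptotes of the quantum-field expansions for Kraichnan model of passive scalar advection"*, arXiv:nlin/0410058

arXiv:2612.50939, *"Anomalous scaling of structure functions in self-similar random incompressible flows"*

Bagnara, M. & Pappalettera, U. 2026, *"A sharp $W^{s,p}$ threshold for Kraichnan's passive scalar"*, arXiv:2612.46979

Balslev, E. & Combes, J. M. 1971, *"Spectral properties of many-body Schrödinger operators with dilatation-analytic interactions"*, Commun. Math. Phys. **22**, 280

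Bernard, D., Gawędzki, K. & Kupiainen, A. 1998, *"Slow modes in passive advection"*, J. Stat. Phys. **90**, 519

Bongioanni, B. & Torrea, J. L. 2006, *"Sobolev spaces associated to the harmonic oscillator"*, Proc. Indian Acad. Sci. Math. Sci. **116**, 337

Brenier, Y. & Gangbo, W. 2003, *"$L^p$ approximation of maps by diffeomorphisms"*, Calc. Var. **16**, 147

Chertkov, M., Falkovich, G., Kolokolov, I. & Lebedev, V. 1995, *"Normal and anomalous scaling of the fourth-order correlation function of a randomly advected passive scalar"*, Phys. Rev. E **52**, 4924

Drivas, T. D., Galeati, L. & Pappalettera, U. 2025, *"Anomalous dissipation and regularization in isotropic Gaussian turbulence"*, arXiv:2509.10211

Evans, D. E. & Høegh-Krohn, R. 1978, *"Spectral properties of positive maps on $C^*$-algebras"*, J. London Math. Soc. **17**, 345

Gawędzki, K. 2002, *"Soluble models of turbulent advection"*, arXiv:nlin/0207058

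Gawędzki, K. & Kupiainen, A. 1995, *"Anomalous scaling of the passive scalar"*, Phys. Rev. Lett. **75**, 3834

Gawędzki, K. & Vergassola, M. 2000, *"Phase transition in the passive scalar advection"*, Physica D **138**, 63

Gilbarg, D. & Trudinger, N. S. 1983, *"Elliptic Partial Differential Equations of Second Order"*, Springer

Gröger, K. 1989, *"A $W^{1,p}$-estimate for solutions to mixed boundary value problems for second order elliptic differential equations"*, Math. Ann. **283**, 679

Hakulinen, V. 2002, *"Passive advection and the degenerate elliptic operators $M_n$"*, arXiv:math-ph/0210001

Hunziker, W. 1986, *"Distortion analyticity and molecular resonance curves"*, Ann. Inst. H. Poincaré Phys. Théor. **45**, 339

Kraichnan, R. H. 1968, *"Small-scale structure of a scalar field convected by turbulence"*, Phys. Fluids **11**, 945

Kunita, H. 1990, *"Stochastic Flows and Stochastic Differential Equations"*, Cambridge University Press

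Meyers, N. G. 1963, *"An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations"*, Ann. Scuola Norm. Sup. Pisa **17**, 189

Pinsky, R. G. 1995, *"Positive Harmonic Functions and Diffusion"*, Cambridge University Press

Shraiman, B. I. & Siggia, E. D. 1995, *"Anomalous scaling of a passive scalar in turbulent flow"*, C. R. Acad. Sci. **321**, 279

Sokal, A. D. 1980, *"An improvement of Watson's theorem on Borel summability"*, J. Math. Phys. **21**, 261

Stroock, D. W. & Varadhan, S. R. S. 1979, *"Multidimensional Diffusion Processes"*, Springer
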